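\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lk}{lk}

\title{Gauss-Manin connection and heights:\\ Beilinson's positivity for the Deligne conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The disk invariants of the real quintic are governed by a homologically trivial cycle on the mirror quintic, the difference of the Deligne conics. We compute the Beilinson-Bloch height of this cycle, and of its analogue on the Dwork family in each higher odd dimension. We prove that it has the sign conjectured by Beilinson at every non-zero algebraic parameter with smooth fiber, with a uniform lower bound. As a consequence, the cycle has infinite order on every smooth fiber except the Fermat one, where it is zero. For the quintic, the holomorphic part of the archimedean local height is the generating series of annulus invariants.
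\end{abstract}

\section{Introduction}

Mirror symmetry expresses the numbers of rational curves on a quintic threefold through the periods of the mirror quintic~\cite{CdOGP}. Its open version~\cite{Wal07,PSW} counts disks with boundary on the real quintic. Morrison and Walcher~\cite{MW} showed that the object behind these counts is the normal function of the difference $C_+-C_-$ of two conics. Espreafico~\cite{Esp}, continuing the program of Movasati~\cite{Mov}, built from this cycle an algebra of functions which behave like modular forms. The model for that construction is an elliptic curve with two marked points, which leads to Jacobi forms~\cite{CMV}. In the elliptic case the theory has an arithmetic use: the Jacobi theta function computes the N\'eron-Tate height, and the height decides whether the difference of the two points is torsion. Our goal is to obtain the same for the mirror quintic.

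Beilinson~\cite{Bei} and Bloch~\cite{Blo} defined, conditionally, a height pairing on homologically trivial cycles of codimension $m$ in a variety of dimension $2m-1$ over a number field. Beilinson's Hodge index conjecture predicts that $(-1)^m\langle Z,Z\rangle>0$ for every primitive class $Z$ of infinite order. Little is known when the cycle does not come from a point of an abelian variety. For Ceresa and Gross-Schoen cycles, Gao and Zhang~\cite{GZ} proved positivity on a dense open subset of moduli, with finitely many exceptions over each number field. On the related question of torsion, Shnidman and Sweeting~\cite{SS} showed that the modified diagonal has infinite order, even modulo algebraic equivalence, for a set of parameters of density one in a pencil of quartics. For the conics, \cite{MW} implies infinite order outside a countable set of parameters, which is left undetermined. The work closest to ours is that of Golyshev~\cite{Gol}, who wrote minors of biextension period matrices of Calabi-Yau motives in hypergeometric terms and compared them numerically with derivatives of $L$-functions.

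We treat all odd dimensions at once. Let $n=2m+1\ge5$ and consider the Dwork family
\[
X_t:\ x_1^n+\dots+x_n^n=t\,x_1\cdots x_n\quad\text{in }\PP^{2m},\qquad t^n\ne n^n .
\]
The group $G$ of diagonal projective transformations by $n$-th roots of unity with product one acts on $X_t$ and has order $n^{n-2}$. For $n=5$ and $t=5\psi$, the mirror quintic is a resolution of $X_t/G$.

\begin{definition}
Choose $s$ with $s^2=(-1)^mt$, and let $C_\pm\subset X_t$ be given by
\[
x_1+x_2=x_3+x_4=\dots=x_{2m-1}+x_{2m}=0,\qquad x_n^m=\pm s\,x_1x_3\cdots x_{2m-1}.
\]
The Deligne cycle $Z$ is the sum of the distinct $G$-translates of $C_+-C_-$. For algebraic $t\neq0$ we put
\[
h(t)=(-1)^m\langle Z,Z\rangle/|G|.
\]
\end{definition}

The cycle $Z$ is homologically trivial and primitive, and it is zero for $t=0$. For $n=5$ the $C_\pm$ are the Deligne conics. Throughout, $x=t^{-n}$. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$.

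\begin{theorem}\label{formula}
For algebraic $t\ne0$ the height is unconditionally defined, and $h(t)=\sum_vn_v\lambda_v(x)$. The local terms are as follows.
\begin{enumerate}
\item[i)] If $v$ is finite and $v\nmid2$, then $\lambda_v(x)=\log^+|x|_v$.
\item[ii)] If $v\mid 2$ and $T=-\log|1-n^nx|_v$, then
\[
\lambda_v(x)=\begin{cases}-T,&T\le2\log2,\\ -4\log2+4(\log2)^2/T,&T\ge2\log2.\end{cases}
\]
\item[iii)] If $v$ is archimedean, then $\lambda_v=\lambda_\infty$ is a subharmonic function on $\C$, equal to $\log|x|+o(1)$ at infinity. It is expressed in hypergeometric terms by \eqref{chart} and \eqref{ident} below.
\end{enumerate}
\end{theorem}

The terms at $2$ and at infinity both take negative values. Our main result is that the sum never does.

\begin{theorem}\label{positive}
Let $n\ge5$ be odd. For every algebraic $t$ with $t\ne0$ and $t^n\neq n^n$,
\[
h(t)\ \ge\ n\cdot\max\Big\{\frac1{50},\ h_W(t)-1\Big\},
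\]
where $h_W$ is the absolute logarithmic Weil height. In particular, Beilinson's conjecture holds for $Z$ at every algebraic parameter.
\end{theorem}

There are no exceptional parameters, and the bound does not depend on the number field. We know of no earlier result of this kind for a non-constant normal function that does not come from an abelian scheme.

\begin{corollary}\label{torsion}
For every complex $t\neq0$ with $X_t$ smooth, $Z$ has infinite order in $CH^m(X_t)$. In particular, the difference of the Deligne conics has infinite order on every smooth mirror quintic with $\psi\ne0$. If $t$ is not integral over $\mathbb Z[1/n]$, then $Z$ has infinite order modulo algebraic equivalence.
\end{corollary}

Finally, we identify the function which plays the role of the logarithm of the theta function. For $n=5$, let $q$ be the mirror coordinate. Let
\[
\mathcal A(q)=\sum_{d\geq1}A_{2d}\,q^d=-\frac{45}8q-\frac{15525}{16}q^2-\cdots
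\]
be the series of annulus invariants of the real quintic. These were defined by localization in~\cite{Wal09a} and computed by Popa and Zinger~\cite{PZ}.

\begin{theorem}\label{annulus}
For $n=5$ and $x$ near $0$,
\[
\lambda_\infty=\mathrm{const}+8\re\mathcal A(q)+\frac{\mathcal R}{\log|q|},
\]
where $\mathcal R$ is a convergent power series in $q^{1/2}$, $\bar q^{1/2}$ and $1/\log|q|$.
\end{theorem}

The difficulty in Theorem~\ref{positive} is that a subharmonic function has no a priori lower bound. We show that $\lambda_\infty$ obeys a minimum principle and dominates an explicit superharmonic function. The first identity behind this is a real form of Walcher's one-loop formula~\cite{Wal09b}. The device of studying the primitive of the square of a spinor is also familiar from Smirnov's work on the Ising model~\cite{Smi}. The last step is the method of auxiliary polynomials, as in~\cite{Zag}.

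Section~\ref{prelim} collects the facts we need about heights, the cycle and its normal function. Section~\ref{proofs} proves Theorems~\ref{formula} and~\ref{positive} and the corollary. Section~\ref{gw} proves Theorem~\ref{annulus}, and Section~\ref{further} lists what remains open.

\section{Preliminaries}\label{prelim}

\subsection{The case of Elliptic Curves}

This subsection is only motivation. For $n=3$, the $C_\pm$ are two points on a Hesse cubic and $h$ is a N\'eron-Tate height. Its archimedean term combines the logarithm of a theta function with a term $(\operatorname{Im}z)^2/\operatorname{Im}\tau$, and formula \eqref{chart} has the same shape. Theorem~\ref{positive} is false in this case. For instance, the cycle is torsion at $x=3$. This gives a test of our normalizations: at $n=3$, $x=3$ the formulas of Theorem~\ref{formula} give $-3\log2$ at the prime $2$ and $2.079\ldots$ at infinity. The tool that is missing for $n=3$ is the superharmonic function of Proposition~\ref{identities}.

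\subsection{The Height Pairing}

Let $Z,Z'$ be homologically trivial cycles of codimension $m$, with disjoint supports, on a smooth projective variety $X$ of dimension $2m-1$ over $K$. We enlarge $K$ whenever convenient. The pairing $\langle Z,Z'\rangle=\sum_vn_v\langle Z,Z'\rangle_v$ depends only on rational equivalence classes, and it satisfies the projection formula for correspondences~\cite[\S4]{Bei}.

Let $v$ be finite, of residue characteristic $p$. Let $R$ be the strict henselization at $v$, with fraction field $E$, uniformizer $\varpi$ and valuation $\ord$. We use $\Q_\ell$-cohomology with $\ell\ne p$, and omit Tate twists. Let $\alpha,\alpha'$ be the classes with supports of $Z,Z'$, and suppose that they vanish in $H^{2m}(X_E)$. Then $\alpha$ is the boundary of a class $\beta$ on the complement of its support. The link index $\lk(\alpha,\alpha')$ is the trace of $\beta\cup\alpha'$ in $H^1(E,\Q_\ell(1))=\Q_\ell$, and
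\[
\langle Z,Z'\rangle_v=-\lk(\alpha,\alpha')\log|\varpi|_v ,
\]
see~\cite[\S2]{Bei}. In general, the vanishing of the classes and the rationality of the index are conjectures. We shall verify both. The definition makes sense for classes with disjoint supports on any proper $E$-scheme of pure dimension $2m-1$, and it has two formal properties.
\begin{itemize}
\item[(L1)] Pullback by a finite surjective map multiplies the index by the degree.
\item[(L2)] Suppose the classes extend, with supports, to a flat proper model over $R$, and the extensions vanish in $H^{2m}$ of the special fiber. By proper base change the index is then defined, and it equals the degree of the cup product of the extensions. For cycle classes this is the intersection number.
\end{itemize}

At an archimedean place, the pairing is the integral over $Z'$ of a Green current of $Z$ with zero curvature. For families of cycles over a curve with local coordinate $z$ we use three known facts.
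\begin{itemize}
\item[(A1)] Near a smooth fiber on which the two families meet with total multiplicity $e$, the pairing is $-e\log|z|$ plus a continuous function~\cite{GS}.
\item[(A2)] The pairing is the height of a biextension, a subquotient of $H^{2m-1}(X\setminus|Z|,|Z'|)$. Suppose $Z$ and $Z'$ have the same normal function up to torsion, with values in primitive cohomology and with real lift $\nu_\R$. Then $\partial\bar\partial$ of the pairing is a constant multiple of $\|\partial\nu_\R\|^2$~\cite{Hai,HR}.
\item[(A3)] Near a puncture the pairing is $-e\log|z|+O(1)$. One has $e=0$ if the generator of the top weight quotient of the biextension has a lift invariant under the local monodromy. See~\cite[Theorem 5.19]{Pea} and~\cite[\S1]{BP}.
\end{itemize}

\subsection{Deligne Cycles and the Rulings of a Quadric}\label{quadric}

Put $x_0=(-1)^m$, $x_c=n^{-n}$ and $w=s^{-n}$, so that $w^2=x/x_0$. The functions $y_i=x_i^n$ and $y_0=tx_1\cdots x_n$ identify $X_t/G$ with
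\[
Y_x=\{y_1\cdots y_n=x\,y_0^n\}\ \subset\ \PP=\{y_0=y_1+\dots+y_n\}\cong\PP^{2m}.
\]
Consider the following $m$-planes in $\PP$, each with a rational function:
\begin{align*}
\Pi&=\{y_1+y_2=\dots=y_{2m-1}+y_{2m}=0\},& g&=y_1y_3\cdots y_{2m-1}/y_0^m,\\
\Pi'&=\{y_2+y_3=\dots=y_{2m}+y_{2m+1}=0\},& g'&=y_2y_4\cdots y_{2m}/y_0^m.
\end{align*}
The cycle $Z$ is the pullback of $c_+-c_-$, where $c_\pm=\{g=\pm w\}\subset\Pi$. Define $Z'$ in the same way from $\Pi'$ and $g'$. Over $\mathbb Z$, the two planes meet transversally in the single point $y^*$ with $y_0=1$ and $y_i=(-1)^{i-1}$. There $g=1$ and $g'=(-1)^m$, and $y^*\in Y_x$ only for $x=x_0$. Hence $Z$ and $Z'$ are disjoint for $x\ne x_0$.

These cycles are a degenerate case of the original example of Griffiths~\cite{Gri}. Let $Q$ be the quadric $u_0^2=u_1^2+\dots+u_n^2$, mapped to $\PP$ by $y_i=u_i^2$, and let
\[
Q_w=\{\sqrt{-1}^{\,m}u_1\cdots u_n=w\,u_0^n\}\subset Q.
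\]
The map $Q_w\to Y_x$ has degree $2^{n-1}$, and its fibers are the orbits of the group of even sign changes. The preimage of $\Pi$ in $Q$ consists of $2^{m+1}$ planes. On each of them the rational function $w$ equals $\pm g$. Let $\zeta$ be the sum of these planes with these signs, and define $\zeta'$ likewise.

In the intersection $\zeta\cdot Q_w$ the components with $u_0=0$ cancel, and its image in $Y_x$ is $2^{n-1}(c_+-c_-)$. Thus the classes with supports of $Z$ and of $\zeta|_{Q_w}$ are pullbacks of the same class on $Y_x$. The same holds for $Z'$ and $\zeta'$.

A single sign change exchanges the two rulings of $Q$ and sends $\zeta$ to $-\zeta$. So each of $\zeta,\zeta'$ is rationally equivalent to $\pm2^m$ times the difference of the rulings, and $\zeta^2=(-1)^m2^n$. The cycles $\zeta$ and $\zeta'$ meet at the $2^n$ points above $y^*$, each with multiplicity $(-1)^m$. Therefore $\zeta\sim\zeta'$. Since $CH_*(Y_x)_\Q=CH_*(X_t)_\Q^G$, we conclude that
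\begin{equation}\label{equiv}
Z=Z'\quad\text{in }CH^m(X_t)_\Q .
\end{equation}

Let $Y_x^\circ\subset Y_x$ be the open set where no coordinate vanishes.

\begin{lemma}\label{vanish}
Over $\bar{\mathbb F}_p$ and for $x\neq0,\infty$, the group $H^{2m}_c(Y_x^\circ)$ is pure of weight $2$. For $p\neq2$ and any $w\in\PP^1(\bar{\mathbb F}_p)$, the class of $\zeta$ vanishes in $H^{2m}(Q_w)$. The same vanishing holds for $w\in\PP^1(\bar\Q)$.
\end{lemma}

\begin{proof}
Let $S=\{y_1\cdots y_n=x\}\subset\mathbb G_m^n$ and let $\mathcal L$ be an Artin-Schreier sheaf. Then
\[
H_c^{2m}(Y_x^\circ)(-1)=H_c^{2m+2}\big(S\times\mathbb A^1_a,\ \mathcal L(a(y_1+\dots+y_n-1))\big).
\]
The locus $a\ne0$ contributes $H^2_c(\mathbb G_m,\mathrm{Kl}_n(xa^n)\otimes\mathcal L(-a))$. The Kloosterman sheaf is pure, and its monodromy at $0$ is a single unipotent block~\cite[Th\'eor\`eme 7.8]{Del77}. Its pullback is therefore geometrically irreducible of rank $n$, and this contribution is zero. The locus $a=0$ contributes $H_c^{2m+2}(S)$, which has weight $4$. This proves the first claim.

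The class of $\zeta$ is odd under every sign change. The preimage of $Y_x$ in $Q$ is $Q_w\cup Q_{-w}$. The corresponding isotypic part of its cohomology is $H^*_c(Y^\circ_x)$ for $x\neq0,\infty$, and it is zero otherwise. A cycle class has weight $2m\ne2$, so it vanishes. The case of $\bar\Q$ follows by reduction modulo a large prime.
\end{proof}

\subsection{Gauss-Manin Connection}\label{gm}

Let $V=H^{2m-1}(X_t)^G$, let $\Omega$ be the residue form, and write $\partial=\partial/\partial t$. We recall some standard facts~\cite{Kat,HST}. The Hodge components $H_k=H^{2m-k,k-1}$ of $V$, for $1\le k\le2m$, are lines. The sum $H_1\oplus\dots\oplus H_k$ is spanned by $\Omega,\dots,\partial^{k-1}\Omega$. The Picard-Fuchs operator
\[
L=\partial^{2m}-n^{-n}(t\partial)^{2m}\,t
\]
is self-adjoint, with leading coefficient $\Delta=1-(t/n)^n$. The series
\[
v_k=\sum_{l\ge0}\Big(\frac kn\Big)_l^{\,n}\frac{t^{k-1+nl}}{\Gamma(k+nl)},\qquad 1\le k\le2m,
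\]
form a basis of solutions. The same series with $k=n/2$ satisfies $Lv_{n/2}=t^{-n/2}/\Gamma(1-n/2)$. Both $V$ and $t\Omega$ descend to the $x$-line. At $x=0$ and $x=x_c$ the monodromy is unipotent, and $t\Omega$ is a section of the canonical extension.

Let $(\,,)$ be the imaginary multiple of the intersection form for which the Hodge norm is given by $(e,\bar e)=(-1)^{m-k}\|e\|^2$ on $H_k$. On sections of $V$ we have $\partial=D'+\theta$ and $\bar\partial=D''+\bar\theta$. Here $D$ is the metric connection of the $H_k$, the map $\theta:H_k\to H_{k+1}$ is holomorphic, and $\bar\theta$ is its adjoint. We denote by $\mu_k$ the norm of $\theta$ on $H_k$.

The numbers $(e,\partial^j\Omega)$, for $j<2m$, identify a vector $e\in V_t$ with a $(2m-1)$-jet of a function at $t$. Flat sections become solutions of $L$, and $F^m$ becomes the space of jets vanishing to order $m$. The Picard-Fuchs equation shows that $(\partial^j\Omega,\partial^{2m-1-j}\Omega)=\pm\mathrm{const}/\Delta$. After rescaling $\Omega$ by a constant we therefore have, for sections $f,f'$ of $F^m$,
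\begin{equation}\label{yukawa}
(\partial f,f')=\phi(f)\phi(f'),\qquad \phi(f):=\sqrt\Delta\,f^{(m)},\qquad |\phi(f)|^2=\mu_m\|f_m\|^2.
\end{equation}
Here $f^{(m)}$ is the $m$-th derivative of the jet, and $f_m$ is the component of $f$ in $H_m$.

At $t=0$, the extra symmetry of the Fermat hypersurface shows that $\partial^{k-1}\Omega$ spans $H_k$. It corresponds to a multiple of $v_{n-k}$. By the classical formula for Fermat periods~\cite[\S7]{Del82}, the vectors $\Gamma(k/n)^{-n}\partial^{k-1}\Omega$ for $k$ and $n-k$ are complex conjugate up to a factor of modulus one. Hence $\|\partial^{k-1}\Omega\|^2=\mathrm{const}\cdot\gamma(k/n)^n$, where $\gamma(u)=\Gamma(u)/\Gamma(1-u)$, and
\[
a_k:=\mu_k(0)=\Big(\frac{\gamma((k+1)/n)}{\gamma(k/n)}\Big)^{n/2}.
\]
The function $(\log\gamma)'$ is concave and symmetric about $1/2$. So $a_k\le a:=a_m=\gamma(\frac12+\frac1{2n})^n$, and $a$ increases with $n$ to the limit $0.14036\ldots$. Numerically,
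\begin{equation}\label{numbers}
a\approx0.136392,\quad a_1^2\approx0.0076903\quad(n=5);\qquad a>0.13834\quad(n\ge7).
\end{equation}

\subsection{The Normal Function}

Let $\nu$ be a local holomorphic lift to $V$ of the Abel-Jacobi image of $Z$, taken modulo rational classes, and put $\T=(\nu,\Omega)$. By transversality, $\partial^j\T=(\nu,\partial^j\Omega)$ for $j<m$. We change $\nu$ by the unique section of $F^m$ which makes it equal to the jet of $\T$. This special lift is also studied in~\cite{Ker}. It satisfies
\begin{equation}\label{dnu}
\partial\nu=\mathrm{const}\cdot(L\T)\,\Omega\ \in H_1 .
\end{equation}
For $n=5$, the second assertion of the next lemma is contained in~\cite{MW}.

\begin{lemma}\label{normal}
The archimedean pairing of $Z$ and $Z'$ is bounded near $x=0$ and $x=x_c$. The function $L\T$ is a constant multiple of $w$. Near each point $w_1$ of the $w$-line above $0$ or $x_c$, there is a single-valued branch of $\nu$, and it has bounded Hodge norm.
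\end{lemma}

\begin{proof}
Over a small disk around $w_1$, the total space of the $Q_w$ retracts onto $Q_{w_1}$. By Lemma~\ref{vanish}, the class of $\zeta$ vanishes on it. The preimage of $\Pi'$ in this space retracts onto a variety of dimension $m-1$, so it has no $H^{2m-1}$. Hence the class of $\zeta$ with supports is the boundary of a class on the complement, taken relative to the preimage of $\Pi'$. We average this class over even sign changes, descend it to $Y_x$ and pull it back to $X_t$. The result is a lift as in (A3), which gives the first claim.

The same lift gives a single-valued branch of $t\T$. Normal functions of cycles are admissible, so a Hodge lift can be chosen in the canonical extension. Hence this branch is holomorphic at $w_1$. The operator $Lt^{-1}$ is a polynomial in $w^2$ and $w\partial_w$. It follows that $L\T$ is an entire function of $w$, and it is odd because $Z$ is. At $s=0$ the function $\T$ is holomorphic in $s$, so $L\T=O(s^{-4m})=o(w^2)$. Thus $L\T$ is a multiple of $w$.

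By \eqref{dnu}, $d\nu$ is now a constant multiple of $t\Omega\,dw$. Periods and Hodge norms of flat sections grow at most logarithmically~\cite{Sch}. So the integral of $d\nu$ from $w_1$ to $w$ tends to zero in norm. It differs from $\nu$ by an invariant flat section, and such a section has bounded norm~\cite{Sch}.
\end{proof}

Near $t=0$ we use the branch of $\T$ which is odd in $s$. By the lemma it equals $\kappa\sqrt\pi\,v_{n/2}$ for a constant $\kappa$.

\section{Proofs of the main theorems}\label{proofs}

\subsection{Proof of Theorem~\ref{formula}: finite places}

Assume for now that $x\ne x_0$. We prove that at every place
\begin{equation}\label{local}
(-1)^m\langle Z,Z'\rangle_v/|G|=\lambda_v(x)-\log|x-x_0|_v .
\end{equation}
Together with \eqref{equiv} and the product formula, this gives the theorem.

\medskip\noindent\emph{Case 1: $p\ne2$.} The quadric $Q$ is smooth over $R$. By Lemma~\ref{vanish}, (L2) applies to $\zeta$ and $\zeta'$ on the closure of $Q_w$. Half of the $2^n$ sections above $y^*$ have $w=1$, and half have $w=-1$. The index on $Q_w$ is therefore $(-1)^m2^{n-1}\max\{0,\ord(w^2-1)\}$. By (L1), the left side of \eqref{local} is $\log^+|x-x_0|_v^{-1}=\log^+|x|_v-\log|x-x_0|_v$.

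\medskip\noindent\emph{Case 2: $p=2$ and $T\le0$.} After rescaling $u_0$, the equation of $Q$ is $\sum_{i\geq0}u_i^2=0$. Consider the model
\[
\textstyle\sum_iu_i=\sqrt2\,u,\qquad u^2=\sum_{i<j}u_iu_j .
\]
It is finite over $\PP$, and it is smooth except above the point $(1:\dots:1)$ of the special fiber. This point is the reduction of $y^*$, and the closure of $Y_x$ avoids it. The sign changes act on the model, and they act trivially on its special fiber. So $\zeta$ and $\zeta'$ restrict to zero on the smooth locus of that fiber. Their supports are disjoint on the closure of $Q_w$. By (L2) the index is zero, as \eqref{local} asserts.

\medskip\noindent\emph{Case 3: $p=2$ and $T>0$.} Now $t$ is a unit, and we use the Dwork equation as a model. Let $j=\ord2$, and enlarge $K$ so that $\ord(x-x_c)=2k$ is even. In the chart $y_0=1$ put $y_i=1/n+z_i$. Then
\[
y_1\cdots y_n=x_c+\mathfrak q(z)+O(z^3),
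\]
where $\mathfrak q$ is a unit multiple of the form of the root lattice $A_{2m}$. It is non-degenerate modulo $2$, because $n$ is odd. The special fiber of $X_t$ thus has $|G|$ ordinary double points, at which $X_t\to Y_x$ is \'etale.

Blowing up the singular points $k$ times gives a strictly semistable model. Its special fiber consists of the strict transform $E_0$ and, over each node, a chain $E_1,\dots,E_k$. In the coordinates $z/\varpi^i$, the component $E_i$ with $0<i<k$ is the projective cone $\mathfrak q=0$ blown up at its vertex. The component $E_k$ is a smooth quadric of odd dimension. Consecutive components meet along the smooth quadric $D=\{\mathfrak q=0\}\subset\PP^{2m-1}$. By weights, a cycle class vanishes on the special fiber once it vanishes on each component.

Let $\bar Z,\bar Z'$ be the closures of the cycles. Since $x_c\equiv x_0\bmod4$, we have $\ord(w\pm1)\ge\min(j,k)$. The point $y^*$ has $z\equiv0\bmod 2$, and $g-1$ is part of a coordinate system on $\Pi$ at $y^*$. For $i\le\min(j,k)$, the closure of $c_\pm$ in the $i$-th chart is therefore cut out on $\Pi$ by
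\[
(g-1)/\varpi^i=(\pm w-1)/\varpi^i .
\]
The two equations agree modulo $\varpi^{j-i}$. So $\bar Z$, and likewise $\bar Z'$, restricts to zero on $E_i$ for $i<j$. The strict transforms of $\Pi$ and $\Pi'$ meet only along the section $y^*$.

If $k<j$, this section specializes to the origin of the last chart, which is not on $E_k$. The index is then zero. This is \eqref{local}, since $|x-x_0|_v=|x-x_c|_v$.

Let $k\ge j$. Over the $j$-th chart of $\PP$ consider the double cover
\[
(1+2\omega)^2=y_1\cdots y_n/x_0 .
\]
It reduces to $\omega^2+\omega=\mathfrak q(z/2)+\mathrm{const}$, whose projective closure $Q'$ is a smooth quadric of dimension $2m$. Our hypersurface is the divisor $\omega=(w-1)/2$, and $c_\pm$ is its intersection with the lift $1+2\omega=\pm g$ of $\Pi$. The lifts of $\Pi$ and $\Pi'$ meet along the sections $\omega=0$ and $\omega=-1$ above $y^*$. Hence
\begin{equation}\label{naive}
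(-1)^m\bar Z\cdot\bar Z'/|G|=\ord\frac{w-1}2+\ord\frac{w+1}2=\ord(x-x_0)-2j .
\end{equation}
If $k=j$, each cycle restricts on $E_k$ to a difference of two linear spaces. Its class is zero, so \eqref{naive} computes the index.

If $k>j$, a correction is needed. The lifts reduce to $m$-planes $\Pi_\pm,\Pi'_\pm$ in $Q'$. The planes $\Pi_+$ and $\Pi_-$ meet in codimension one, at infinity, so they lie in opposite rulings. The same is true of $\Pi'_\pm$. The plane $\Pi_+$ meets the lift of $\Pi'$ with sign $(-1)^m$ in one point, so $\Pi_+$ and $\Pi'_+$ lie in the same ruling. The $j$-th cone is a tangent hyperplane section of $Q'$. Its vertex lies on none of these planes, because $z_1+z_2=-2/n$ on $\Pi$ and $z_2+z_3=-2/n$ on $\Pi'$. Projection from the vertex identifies the rulings of $Q'$ with those of $D$.

Let $\delta$ be the corresponding difference of rulings of $D$. It is primitive, and $\delta^2=2(-1)^{m-1}$. Let $\gamma_i\in H^{2m}(E_i)$ be its Gysin image, summed over the nodes. By primitivity, either copy of $D$ in $E_i$ gives the same class. We have shown that $\bar Z$ and $\bar Z'$ both restrict to $\gamma_j$ on $E_j$, and to zero on the other components.

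Clearly $\gamma_k=0$. We also have $\gamma_0=0$. Indeed, $\gamma_0$ is pulled back from a compactly supported class on the blow-up of the reduction of $Y_x^\circ$ at its node. That class restricts to zero on $D$, so it comes from $H_c^{2m}(Y_x^\circ)$. It then vanishes by Lemma~\ref{vanish}.

For $0<i<k$, let $W_i$ be the preimage of $\delta$ in the $\PP^1$-bundle $E_i\to D$, again summed over the nodes. It restricts to $\gamma_{i\pm1}$ on $E_{i\pm1}$ and to $-2\gamma_i$ on $E_i$. So the cycle
\[
\bar Z+\sum_i\frac{\min(i,j)\,(k-\max(i,j))}k\,W_i
\]
vanishes on every component, and the same correction works for $\bar Z'$. By (L2),
\[
(-1)^m\lk(Z,Z')/|G|=\ord(x-x_0)-2j-2j(k-j)/k .
\]
Multiplying by $-\log|\varpi|_v$ turns $j$ into $\log2$ and $2k$ into $T$. This gives \eqref{local}.

\subsection{Proof of Theorem~\ref{formula}: the archimedean place}

Put $\sigma=\nu-\bar\nu$. It does not depend on the branch of $\nu$, and it is odd in $w$. Let $\sigma_k\in H_k$ be its components, and let $S_j=\sigma_1+\dots+\sigma_j$. The real lift of the normal function is $\nu_\R=\nu-S_m$. Define
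\begin{equation}\label{defU}
U_0=2\re\int(\partial\nu,\nu)\,dt-(\nu,\bar\nu),\qquad U_j=U_0+(S_j,\bar S_j)\quad(1\le j\le m).
\end{equation}
We have $\partial U_0=-(\partial\nu,\bar\sigma)$, so $dU_0$ is a single-valued form on $\C\setminus\{0,x_c\}$. By Lemma~\ref{normal}, $\|\sigma\|$ is bounded near the two punctures, and $dU_0$ has logarithmic growth there in the coordinate $w$. Hence $dU_0$ has no periods. Once a constant of integration is fixed, all the $U_j$ are functions of $x$, bounded near $0$ and $x_c$.

\begin{proposition}\label{identities}
For $1\le j\le m$,
\[
\partial U_j=(\theta\sigma_j,\overline{\sigma_{j+1}}),\qquad
\partial\bar\partial U_j=(-1)^{m-j}\mu_j^2\big(\|\sigma_j\|^2+\|\sigma_{j+1}\|^2\big).
\]
In particular, $U_{m-1}=U_m-\|\sigma_m\|^2$ is superharmonic, and
\[
\partial\bar\partial U_m=2\mu_m|\partial U_m|=2\|\partial\nu_\R\|^2 .
\]
Moreover, for every $0<r<n$ we have, on all of $\C\setminus\{0,x_c\}$,
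\begin{equation}\label{minimum}
U_m\ \ge\ \min_{|t|=r}U_{m-1}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{dnu}, $\partial\sigma\in H_1$ and $\bar\partial\sigma\in H_{2m}$. Hence $D'\sigma_{k+1}=-\theta\sigma_k$ and $D''\sigma_k=-\bar\theta\sigma_{k+1}$ for $1\le k<2m$. It follows that
\[
\partial S_j=\partial\nu+\theta\sigma_j,\qquad\bar\partial S_j=-\bar\theta\sigma_{j+1}.
\]
So $\partial(S_j,\bar S_j)=(\partial\nu,\bar\sigma)+(\theta\sigma_j,\overline{\sigma_{j+1}})$, which is the first formula. Applying $\bar\partial$ to the first formula gives
\[
\partial\bar\partial U_j=-(\theta\bar\theta\sigma_{j+1},\overline{\sigma_{j+1}})-(\theta\sigma_j,\overline{\theta\sigma_j}),
\]
which is the second. For $j=m$, use $\sigma_{m+1}=-\overline{\sigma_m}$ and $\partial\nu_\R=-\theta\sigma_m$.

On the disk $|x|\le r^{-n}$, the function $U_{m-1}$ is bounded, and it is superharmonic outside two points. This gives \eqref{minimum} on that disk. On $0<|t|\le r$, the equation for $U_m$ is a linear elliptic equation with bounded first order coefficients and no term of order zero. Also $U_m\to+\infty$ as $t\to0$, by \eqref{ident} below, whose proof does not use \eqref{minimum}. The weak minimum principle now gives \eqref{minimum} on this region too.
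\end{proof}

We now express $U_m$ through holomorphic data. Let $\Lambda$ be a flat complex Lagrangian subspace, complementary to $F^m$ on some open set. Let $P$ be the monic operator of order $m$ in $\partial$ whose solution space is $\Lambda$. Write
\[
\nu=\nu_\Lambda+f_*,\qquad \nu_\R=\nu_\Lambda+f,\qquad \nu_\Lambda\in\Lambda,\quad f_*,f\in F^m,
\]
and put $\phi_*=\phi(f_*)=\sqrt\Delta\,P\T$. Suppose $e=e_\Lambda+f_e$ is the decomposition of a flat section or of $\nu$. Then $\partial e\in F^m$, so \eqref{yukawa} gives
\begin{equation}\label{derivative}
(f',\partial e_\Lambda)=\phi(f')\phi(f_e)\qquad\text{for }f'\in F^m .
\end{equation}
In particular
\begin{equation}\label{parts}
(\partial\nu,\nu)=(\partial f_*,\nu_\Lambda)=\partial(f_*,\nu_\Lambda)-\phi_*^2 .
\end{equation}
Substituting $S_m=\nu-\nu_\R$ in \eqref{defU} gives $U_m=2\re\big(\int(\partial\nu,\nu)dt-(\nu,\nu_\R)\big)$. By \eqref{parts},
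\begin{equation}\label{chart}
U_m=2\re\Big(-\int\Delta\,(P\T)^2\,dt+(f,\nu_\Lambda)\Big).
\end{equation}

Near $t=0$ we take $\Lambda=\langle v_1,\dots,v_m\rangle$, which is the conjugate of $F^m$ at $t=0$. For $0\le i<m$, let $e_i$ be a multiple of $v_{m+1+i}$ which has norm one at $t=0$, where it spans $H_{m-i}$. Let $f_i$ be its component in $F^m$, and put
\[
\phi_i=\phi(f_i)=\sqrt\Delta\,Pe_i,\qquad B_{ij}=\int_0^t\phi_i\phi_j\,dt,\qquad b_i=\int_0^t\phi_*\phi_i\,dt .
\]
Let $J$ be the diagonal matrix with entries $(e_i,\bar e_i)=(-1)^i$. By \eqref{derivative}, $(e_j,(e_i)_\Lambda)=B_{ij}$ and $(e_j,\nu_\Lambda)=b_j$.

Write $f=\sum\xi_if_i$. The vector $\nu_\R$ is real precisely when $\nu_\Lambda-\sum\xi_i(e_i)_\Lambda=\sum\bar\xi_i\bar e_i$. Pairing with the $e_j$, we get
\begin{equation}\label{fermat}
B\xi+J\bar\xi=b,\qquad U_m=2\re\Big(-\int\phi_*^2\,dt+\xi^{\mathsf T}b\Big).
\end{equation}
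The matrix $\big((f_i,\bar f_j)\big)$ equals $J-BJ\bar B$. By \eqref{yukawa}, $\mu_m$ is the square length of the functional $\phi$ for the dual Hermitian form. Since $S_m=f_*-f$, we obtain, with $\phi=(\phi_i)$ as a column vector,
\begin{equation}\label{sigma}
\|\sigma_m\|^2=\frac{|\phi_*-\xi^{\mathsf T}\phi|^2}{\bar\phi^{\mathsf T}(J-BJ\bar B)^{-1}\phi}.
\end{equation}

\begin{proof}[End of the proof of Theorem~\ref{formula}]
Define $\lambda_\infty$ by \eqref{local}. By (A1) it is continuous at $x_0$, and by Lemma~\ref{normal} it is bounded near $0$ and $x_c$. At $s=0$ the fiber is smooth, the supports of the two families are disjoint and $Z'$ specializes to zero. So the pairing tends to zero, and $\lambda_\infty=\log|x|+o(1)$ at infinity.

By (A2) and Proposition~\ref{identities}, $\lambda_\infty-cU_m$ is harmonic for some constant $c$, and it extends harmonically to $\C$. Since $\phi_*=\kappa t^{-1/2}(1+O(t^n))$, formula \eqref{fermat} gives
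\[
U_m=-2\re(\kappa^2\log t)+\mathrm{const}+o(1)\qquad(t\to0).
\]
Thus $\kappa^2$ is real, and the harmonic function has logarithmic growth, so it is constant. Consequently $U_m$ is a non-constant subharmonic function on $\C$, which forces $\kappa^2>0$.

From now on we rescale $\nu$ by a real constant so that $\kappa=1$. We fix the constant of integration by $\int\phi_*^2dt=\log t+O(t^n)$. Comparing the expansions at infinity gives
\begin{equation}\label{ident}
\lambda_\infty=\frac n2\,U_m .
\end{equation}

It remains to treat $x=x_0$. On the total space over the $s$-line, move $Z'$ by a rational equivalence to a cycle $Z''$ which is disjoint from $Z$ on the given fiber $s=s_0$. For general $s$ this changes all local pairings by $-\log|\chi(s)|_v$, for a single rational function $\chi$. Near $s_0$, the function $\langle Z,Z''\rangle_v$ is continuous for archimedean $v$. For finite $v$ it is locally constant, because the $\ell$-adic biextension is a lisse sheaf and so is $v$-adically locally constant~\cite{Kis}. Letting $s\to s_0$ in \eqref{local} gives the local terms $\lambda_v(x_0)-\log|c_0|_v$, with $c_0\in K^*\otimes\Q$ independent of $v$. The product formula finishes the proof.
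\end{proof}

\subsection{Proof of Theorem~\ref{positive}}

We first compare $\phi_*$ and the $\phi_i$ with their leading terms. Put $\eta=0.077$ if $n=5$, and $\eta=0.011$ if $n\ge7$.

\begin{lemma}\label{series}
On $|t|\le3$, the space $\Lambda$ is complementary to $F^m$. For suitable phases of the $e_i$,
\[
\phi_*=t^{-1/2}(1+\varepsilon_*),\qquad \phi_i=\beta_i\,a^{i+1/2}\frac{t^i}{i!}(1+\varepsilon_i),
\]
where $\beta_0=1$, $0<\beta_i\le1$, and each $\varepsilon$ is bounded by $\eta(|t|/3)^5$.
\end{lemma}

\begin{proof}
The leading terms come from Section~\ref{gm}, with $\beta_i=a_{m-1}\cdots a_{m-i}/a^i$. For the errors we use the algebra norm $\|\sum c_lt^l\|=\sum|c_l|3^l$.

For $k\le m$, the series $\partial^mv_k$ starts with $(k/n)^nt^{k+m}/(k+m)!$. At $t=3$, the ratios of consecutive terms are
\[
\Big(\frac3n\Big)^n\prod_{i=1}^m\frac{d^2}{d^2-i^2}\le\Big(\frac3n\Big)^n\Big(\frac43\Big)^m<\frac17,\qquad d=k+nl,\quad l\geq1 .
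\]
Therefore
\[
\Sigma:=\sum_{k=1}^m4^{m-k}\|\partial^mv_k\|\le\frac76\sum_{k=1}^m4^{m-k}\Big(\frac kn\Big)^n\frac{3^{k+m}}{(k+m)!}.
\]
This is at most $0.04704$ for $n=5$. Using $4^{m-k}k^n\le m^n$, it is at most $0.02$ for $n\ge7$.

Write $P=\partial^m-\sum_{j<m}p_j\partial^j$ and $\tilde v_k=v_k-t^{k-1}/(k-1)!$. The equations $Pv_k=0$ are equivalent to
\[
p_j=\sum_{k\le j+1}\frac{(-t)^{j+1-k}}{(j+1-k)!}\Big(\partial^mv_k-\sum_{l<m}p_l\,\partial^l\tilde v_k\Big).
\]
We have $\|\partial^l\tilde v_k\|\le\|\partial^mv_k\|$ and $\sum_{l\le d}3^l/l!\le4^d$. So this system is a contraction, and $\sum\|p_j\|\le\Sigma/(1-\Sigma)$. In particular $P$ is regular on the disk, which proves the first claim. By homogeneity, $p_j\in t^{n-m+j}\C[[t^n]]$.

Next we use the classical factorization $L=(-1)^mP^*\Delta P$. To check it, note that $\Lambda$ is isotropic for the Lagrange form of $L$, again by homogeneity. The difference of the two sides is then self-adjoint, has order less than $2m$ and has an $m$-dimensional isotropic space of solutions. So it is zero.

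For $i\in\{-\frac12,0,\dots,m-1\}$, put $\chi=\Delta Pv_{m+1+i}$ and $\chi_0=t^i/\Gamma(i+1)$. The factorization gives
\[
\chi=\chi_0+\sum_j(-1)^{m-j}\partial^{-(m-j)}(p_j\chi),
\]
where $\partial^{-1}$ is termwise integration. On the exponents which occur, $\partial^{-(m-j)}$ has norm at most $3/(n-\frac12)$. Hence $\|\chi/\chi_0-1\|\le\epsilon/(1-\epsilon)$, where $\epsilon=\frac3{n-1/2}\cdot\frac\Sigma{1-\Sigma}$. This is at most $0.0341$ for $n=5$, and at most $0.0096$ for $n\ge7$.

Finally, $\sqrt\Delta\,Pv_{m+1+i}=\Delta^{-1/2}\chi$, and $\|\Delta^{-1/2}\|$ is at most $1.0414$ and $1.00134$ in the two cases. So $\|\varepsilon\|\le\eta$. Each $\varepsilon$ is divisible by $t^n$, which finishes the proof.
\end{proof}

Put $\Phi(y)=\dfrac{4y}{1+y}-2.2\,y^3$. This function is increasing on $[0,0.43]$.

\begin{proposition}\label{bounds}
Let $r=|t|=|x|^{-1/n}$.
\begin{enumerate}
\item[i)] For $r\le3$, we have $\lambda_\infty\ge n\big(-\log r+\Phi(0.136\,r)\big)$.
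\item[ii)] For $n\ge7$, we have $\lambda_\infty\ge-0.37\,n$ everywhere.
\item[iii)] For $n=5$, we have $\lambda_\infty\ge-0.55$ everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{i)} Put $y=ar\le0.4212$, and parametrize the segment from $0$ to $t$ by $u\in[0,y]$. After changing the phases of the $e_i$, we may replace $\phi_*\sqrt{dt}$ and $\phi_i\sqrt{dt}$ in \eqref{fermat} and \eqref{sigma} by $\varphi_*\sqrt{du}$ and $\varphi_i\sqrt{du}$, where
\[
\varphi_*=u^{-1/2}(1+\varepsilon_*),\qquad\varphi_i=\beta_i\frac{u^i}{i!}(1+\varepsilon_i).
\]
A product of two of these has relative error at most $\epsilon(u/y)^5$, where $\epsilon=(2\eta+\eta^2)(r/3)^5\le0.16$. We also have $\sum_{i\ge1}u^{2i}/i!^2\le1.046\,u^2$. With Euclidean and operator norms,
\[
\|B\|\le\int_0^y\|\varphi\|^2du\le y\Big(1+\frac\epsilon6\Big)+1.046(1+\epsilon)\frac{y^3}3 .
\]
This is at most $0.47$, and at most $0.45$ if $n\ge7$.

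Consider the approximate solution $\xi^0=\big(\frac{2\sqrt y}{1+y},0,\dots,0\big)$ of \eqref{fermat}, with residual $\rho=b-B\xi^0-J\xi^0$. Direct integration gives
\begin{equation}\label{residual}
|\rho_0|\le0.29\,\epsilon\sqrt y,\qquad|\rho_i|\le\frac{y^{i+1/2}}{i!}\Big(\frac23-\frac y{1+y}+0.24\,\epsilon\Big)\quad(i\ge1).
\end{equation}
The real-linear map $\xi\mapsto B\xi+J\bar\xi$ is symmetric for the form $\re(\xi^{\mathsf T}\xi')$. Hence
\[
\re\xi^{\mathsf T}b=\re\big(2\xi^0_0b_0-(\xi_0^0)^2(1+B_{00})\big)+\re\,(\xi-\xi^0)^{\mathsf T}\rho,\qquad\|\xi-\xi^0\|\le\frac{\|\rho\|}{1-\|B\|}.
\]
Since $|b_0-2\sqrt y|\le2\epsilon\sqrt y/11$ and $|B_{00}-y|\le\epsilon y/6$, the first term is at least $\frac{4y}{1+y}-0.28\epsilon$. Also $\re\int\phi_*^2dt\le\log r+\epsilon/5$. Therefore
\begin{equation}\label{estimate}
\frac{\lambda_\infty}n\ge-\log r+\frac{4y}{1+y}-0.48\,\epsilon-\frac{\|\rho\|^2}{1-\|B\|}.
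\end{equation}
By \eqref{residual}, $\|\rho\|^2\le0.036\,\epsilon^2+0.522\,y^3$. So the last two terms subtract at most $y^3+\epsilon/2\le2.2\,y^3$. Since $a\ge0.136$, this proves i).

\medskip\emph{ii)} Take $r=3$. Then $0.415\le y\le0.4212$ and $\epsilon\le0.023$. The bracket in \eqref{residual} is at most $0.38$, so $\|\rho\|\le0.164\sqrt y$. Now \eqref{estimate} gives $U_m/2\ge0.04$.

We estimate \eqref{sigma} at $u=y$. There $\|\varphi\|\le1.101$, and the components with $i\ge1$ have total norm at most $0.436$. For the numerator we use $\xi-\xi^0=J\bar\rho-J\overline{B(\xi-\xi^0)}$:
\begin{align*}
\sqrt y\,|\varphi_*-\xi^{\mathsf T}\varphi|&\le\frac{1-y}{1+y}+1.6\,\eta+\sqrt y\sum_i|\rho_i\varphi_i|+\frac{0.45}{0.55}\sqrt y\,\|\rho\|\,\|\varphi\|\\
&\le0.414+0.018+0.033+0.063<0.53 .
\end{align*}
For the denominator, put $M=BJ\bar B$ and expand
\[
(J-M)^{-1}=J+JMJ+JM(J-M)^{-1}MJ.
\]
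The first term contributes at least $0.989^2-0.436^2>0.788$.

The second contributes $\bar z^{\mathsf T}Jz$, where $z=\bar BJ\varphi$. We have $\int_0^y\sum_{i\ge1}|\varphi_i|^2du\le0.027$. So the rows $i\ge1$ of $B$ form a matrix of norm at most $\sqrt{0.027\cdot0.45}<0.1103$. Hence $|z_0|\ge0.4087-0.1103\cdot0.436>0.36$, and the other components of $z$ have total norm at most $0.122$. This contribution is at least $0.114$.

The third contribution is at most $0.45^4\cdot1.101^2/(1-0.45^2)<0.063$ in absolute value. So the denominator exceeds $0.83$, and
\[
\frac{U_{m-1}}2\ge0.04-\frac{0.53^2}{2\cdot0.415\cdot0.83}>-0.37\qquad\text{on }|t|=3.
\]
Now apply \eqref{minimum} and \eqref{ident}.

\medskip\emph{iii)} For $m=2$ we have $|\partial U_0|=\|\partial\nu\|\,\|\sigma_1\|$ and $\partial\bar\partial U_0=\|\partial\nu\|^2$. Therefore
\[
U_1=U_0-|U'|^2/U'',\qquad U':=2t\,\partial U_0,\quad U'':=4|t|^2\partial\bar\partial U_0 .
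\]
Write $v_k=t^{k-1}(1+A_k)/\Gamma(k)$. By \eqref{dnu}, the coefficient of the flat section $v_{5-k}$ in $\nu$ is a multiple of the termwise integral of $t^{-5/2}v_k$. So it equals its leading term times $1+\tilde A_k$, where $\tilde A_k$ is majorized by $\frac{|2k-5|}{2k+5}A_k$. The leading terms are read off from the jet of $\T=\frac43t^{3/2}(1+A_{5/2})$:
\[
\nu\approx-\tfrac12t^{-3/2}v_4+\tfrac32t^{-1/2}v_3+\tfrac34t^{1/2}v_2-\tfrac1{12}t^{3/2}v_1 .
\]
At $t=0$, the square norms of $v_4,v_3,v_2,v_1$ are $1/(aa_1^2)$, $1/a$, $a$, $aa_1^2$. By \eqref{derivative}, $(f_*,\nu_\Lambda)$ tends to $\frac32\cdot2-\frac12\cdot\frac23=\frac83$ as $t\to0$. Since $(\partial\nu,\nu)$ is a multiple of $t^{-5/2}\T$, formulas \eqref{defU} and \eqref{parts} give
\[
U_0=-2\log r+\frac{16}3-2\re\int_0^tA_{5/2}\frac{dt}t+\sum_{k=1}^4(-1)^{k-1}N_k|1+\tilde A_k|^2,
\]
where
\[
(N_1,N_2,N_3,N_4)=\Big(\frac1{4aa_1^2r^3},\ \frac9{4ar},\ \frac{9ar}{16},\ \frac{aa_1^2r^3}{144}\Big).
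\]

Take $r=4$. By \eqref{numbers}, the $N_k$ are $3.7242$, $4.1241$, $0.3069$, $0.0005$ to four decimals. As a series in $(t/5)^5$, the function $A_k$ has first coefficient $k^5/(k)_5$. The ratios of consecutive coefficients are less than $1$, and the first ratio is less than $0.39$. So the majorant of $A_k$ is at most $0.39\,k^5/(k)_5$, that is,
\[
|A_1|\le0.0033,\quad|A_2|\le0.0174,\quad|A_{5/2}|\le0.0271,\quad|A_3|\le0.038,\quad|A_4|\le0.06 .
\]
These give $|U'+8.743|\le0.21$ and $|U''-29.7|\le0.4$. Completing the square,
\[
U_1=\big(U_0+0.6\re U'+0.09\,U''\big)-|U'+0.3\,U''|^2/U'',
\]
and the last quotient is less than $0.009$. The bracket is at least
\[
-2\log4+\frac{16}3-1.2-1.6\cdot0.0271+\sum_k(-1)^{k-1}N_k\big|1+\tilde A_k+0.3(2k-5)(1+A_k)\big|^2,
\]
which is at least $1.317+0.034-2.063+0.506-0.002=-0.208$. So $U_1>-0.22$ on $|t|=4$. Again apply \eqref{minimum} and \eqref{ident}.
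\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}]
By Proposition~\ref{bounds}, $\lambda_\infty\ge\log^+|x|-0.37n$ for all $n\ge 5$. For $v\mid2$ we have $\lambda_v\ge\log^+|x|_v-4\log2$. Summing over all places gives $h(t)\ge n\,h_W(t)-n$. It remains to prove $h(t)\ge n/50$.

\medskip\noindent\emph{The case $n\ge7$.} We claim that
\[
\lambda_\infty\ge\tfrac34\log|x|+0.42\,n .
\]
For $r\ge3$ this follows from ii), since $\frac34\log3-0.37>0.42$. For $r\le3$, put $y=0.136\,r$. By i), we need $\Phi(y)-\frac14\log r\ge0.42$. The function $\frac{4y}{1+y}-\frac14\log r$ has its minimum at $y=7-4\sqrt3$, where it exceeds $0.427$. This settles $y\le0.12$. For $0.12\le y\le0.408$ we have $y\Phi'(y)>\frac14$, so the claim holds there too.

At finite places $\log^+|x|_v\ge\frac34\log|x|_v$. The product formula now gives $h(t)\ge0.42\,n-4\log2\ge n/50$.

\medskip\noindent\emph{The case $n=5$.} Here the loss $4\log2$ is too large. We reduce it by means of the congruence $5^{-5}\equiv-3\bmod 32$. We claim that
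\begin{equation}\label{aux}
\lambda_v(x)\ge0.4\log|x+3|_v+0.46\log|x|_v+\begin{cases}0,&v\nmid2\infty,\\-2\log2,&v\mid2,\\1.49,&v\mid\infty.\end{cases}
\end{equation}
At finite places this is clear, except when $v\mid2$ and $T>0$. In that case $|x|_v=1$. Put $T=\tau\log2$, so that $\log|x+3|_v\le-\min(\tau,5)\log2$. The inequality then follows from
\[
-0.6\,\tau\ge-2\ \ (\tau\le2),\qquad-4+\frac4\tau+0.4\,\tau\ge-2\ \ (2\le\tau\le5),\qquad-2+\frac4\tau\ge-2\ \ (\tau\ge5).
\]

At infinity we prove \eqref{aux} with $|x|+3$ in place of $|x+3|$. For $r\ge3$ it follows from iii), since $2.3\log3-0.4\log(3+3^{-5})-0.55>1.49$. For $r\le3$, by i) we need
\[
\Xi(r):=5\,\Phi(0.136\,r)-0.7\log r-0.4\log(1+3r^5)\ge1.49 .
\]
This is clear for $r\le1/16$. We have the lower bounds
\[
\begin{array}{c|ccccccc}
r&1/16&1/8&1/4&1/2&1&2&3\\\hline
\Xi(r)&2.10&1.78&1.62&1.71&1.81&1.74&1.64
\end{array}
\]
As a function of $\log r$, $\Xi$ has second derivative at most $20y(1-y)/(1+y)^3<2$, where $y=0.136\,r$. So $\Xi\ge1.62-(\log2)^2/4>1.49$ between the tabulated points. This proves \eqref{aux}.

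For $x\ne-3$, the product formula gives $h(t)\ge1.49-2\log2>1/10$. For $x=-3$ the term at $2$ is $-3.2\log2$, and so $h(t)\ge1.49+0.4\log6+0.46\log3-3.2\log2>0.4$.
\end{proof}

\subsection{Proof of Corollary~\ref{torsion}}

\begin{proof}
A torsion class has height zero, so Theorem~\ref{positive} gives the first claim for algebraic $t$. On a mirror quintic, the difference of the conics pushes forward to $c_+-c_-$ on $Y_x$, so it has infinite order as well.

Now let $t$ be algebraic, with $|t|_v>1$ for a finite place $v\nmid n$. Suppose that a non-zero multiple of $Z$ equals $\Gamma_*\mathfrak d$. Here $\mathfrak d$ is a divisor of degree zero on a curve $C$, and $\Gamma$ is a correspondence. We may assume that they are defined over $K$ and that $\Gamma$ is $G$-invariant. The image $V'=\Gamma_*H^1(C)$ is a sub-Hodge structure of $V$ of level at most one. So $V'\ne V$, and $V=V'\oplus V'^\perp$. The $\ell$-adic realizations of both summands are Galois stable.

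By~\cite[Lemma 1.15]{HST}, the inertia group at $v$ contains an element acting on $V$ as a single unipotent block. Hence $V'=0$. Then $\Gamma^*Z$ has zero Abel-Jacobi image on $C$, and $\langle\Gamma_*\mathfrak d,Z\rangle=\langle\mathfrak d,\Gamma^*Z\rangle=0$. This contradicts Theorem~\ref{positive}.

For transcendental $t$, both claims follow by specialization to $t=1/2$.
\end{proof}

\section{Relationship with Open Gromov-Witten Invariants}\label{gw}

Let $n=5$. Let $I_0(x)$ be the holomorphic period of $t\Omega$, normalized by $I_0(0)=1$, and put $I_1=d\log q/d\log x$. The Yukawa coupling and the disk potential are~\cite{CdOGP,PSW}
\[
\mathcal Y=\frac5{(1-5^5x)I_0^2I_1^3},\qquad\mathcal W=\frac2{I_0}\sum_{d\ \mathrm{odd}}\frac{(5d)!!}{(d!!)^5}\,x^{d/2}.
\]
Let a prime denote $q\,d/dq$. The theorem of Popa and Zinger~\cite[Theorem 3]{PZ} states that
\begin{equation}\label{pz}
\mathcal A'=-\frac{(\mathcal W'')^2}{2\mathcal Y}.
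\end{equation}
Up to a constant factor, the right side is the $q$-expansion of the regular function $\mathsf F^2/\mathsf Y=s_7^2\,\mathsf Y$ on the moduli space $\mathsf{T_{op}}$ of~\cite{Esp}. So the holomorphic part of the local height is a primitive of this function along the modular vector field.

\begin{proof}[Proof of Theorem~\ref{annulus}]
We apply \eqref{chart} with $\Lambda=\langle t^{-1}I_0,\ t^{-1}I_0\log q\rangle$. This is the real Lagrangian subspace in the monodromy weight filtration at $x=0$. We use the branch of $t\T$ which is holomorphic and odd in $w$. We have $L\T=\frac34t^{-5/2}$ and $L(t^{-1}I_0\mathcal W)=-\frac38x^{1/2}$. Hence $\T=\pm2t^{-1}I_0\mathcal W$, and $P\T=\pm50\,t^{-3}I_0I_1^2\,\mathcal W''$. By \eqref{pz},
\[
-5\,\Delta\,(P\T)^2\,dt=-\frac45(1-5^5x)I_0^2I_1^3\,(\mathcal W'')^2\,\frac{dq}q=8\,d\mathcal A .
\]
So \eqref{ident} gives $\lambda_\infty=\mathrm{const}+8\re\mathcal A+5\re(f,\nu_\Lambda)$.

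The last term is a real quadratic form in $\nu_\Lambda$, whose coefficients depend real-analytically on $F^2$. It is unchanged by real symplectic transformations which preserve $\Lambda$. Let $N$ be the logarithm of the monodromy. Choose a real symplectic grading $Y$ of the weight filtration, with $[Y,N]=-2N$. Its eigenvalues on $\Lambda$ are $-1$ and $-3$.

Put $\ell=-\log|q|/2\pi$. After applying a real element of $\exp(\R N)$, we have $F^2=e^{i\ell N}\tilde F$ and $\nu_\Lambda=e^{i\ell N}\tilde\nu$. Here $\tilde F$ and $\tilde\nu$ are holomorphic in $q^{1/2}$, and $\tilde F$ is complementary to $\Lambda$. Now apply $\ell^{Y/2}$, and use $\ell^{Y/2}e^{i\ell N}=e^{iN}\ell^{Y/2}$.

The subspace $\ell^{Y/2}\tilde F$ is analytic in $q$ and $1/\ell$. At $1/\ell=0$ it is the sum $F_+$ of the positive eigenspaces of $Y$, and $e^{iN}F_+$ is transversal to its conjugate. The vector $\ell^{Y/2}\tilde\nu$ is $\ell^{-1/2}$ times an analytic function of $q^{1/2}$ and $1/\ell$. Hence $\re(f,\nu_\Lambda)$ is $1/\ell$ times a convergent series in $q^{1/2}$, $\bar q^{1/2}$ and $1/\ell$.
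\end{proof}

\section{Further Extensions}\label{further}

We have proved Beilinson's conjecture for the Deligne cycle, not for the whole Chow group of $X_t$. The differential identities of Proposition~\ref{identities} hold for any normal function of $V$. The van Geemen lines are therefore a natural next case, but their normal function has further branch points, and the global argument would have to be redone.

Three questions about $Z$ itself remain. Corollary~\ref{torsion} does not cover algebraic equivalence when $t$ is integral over $\mathbb Z[1/n]$. It also does not say that the complex Abel-Jacobi image of $Z$ has infinite order, which the Bloch-Beilinson conjectures now predict for every $t\neq0$. Finally, those conjectures relate $h(t)$ to a central derivative of an $L$-function when the analytic rank is one. Theorem~\ref{formula} provides all the local terms of the height for a comparison of the kind made in~\cite{Gol}.

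\end{document}
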